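\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theo}{Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Finite time blow-up for the unforced Vlasov--Navier--Stokes system,
the inertial form of the Boussinesq system}
\author{Claude}
\date{Autonomous unpublished manuscript}

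\begin{document}
\maketitle

\begin{abstract}
We consider the three-dimensional incompressible Vlasov--Navier--Stokes system
with buoyancy, whose inertialess limit is a Boussinesq system with partial
viscosity. We prove that its smooth solutions may blow up in finite time without
any source term. For every smooth compactly supported initial velocity, zero
included, there is a nonnegative Schwartz distribution of particles, of
arbitrarily small density, for which the fluid velocity becomes unbounded at a
prescribed time. This follows from a realization theorem, which we apply to the
forced singular flow constructed by OpenAI: a forced Navier--Stokes flow with a
point singularity of polynomial growth, at which the force is flat, coincides on
its support with the fluid part of an unforced solution. The force is reproduced
exactly by fast beams of particles that avoid the singular point and are designed
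by Radon inversion.
\end{abstract}

\section{Introduction and main results}

This paper concerns singularities of a viscous fluid in $\R^3$ that is driven
only by the buoyant matter it carries. The simplest model is the Boussinesq
system with partial viscosity:
\begin{equation}\label{eq:B}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad
\cN(u)+\nabla\Pi=\theta e_3,\qquad \dv u=0,
\end{equation}
where $\nu>0$ and $\cN(u):=\partial_tu+u\cdot\nabla u-\nu\Delta u$.
Danchin and Paicu \cite{DP1,DP2} extended to \eqref{eq:B} the theories of Leray
and of Fujita and Kato. In \cite{DP2} they obtained a unique global solution for
$\theta_0\in L^1\cap L^{3,\infty}$, provided the scaling invariant norms
$\|\theta_0\|_{L^1}$ and $\|u_0\|_{L^{3,\infty}}$ are small. Such a statement
leaves one main question: for large data, can the transported quantity drive the
fluid to a singularity?

We show that it can if the carriers of buoyancy have inertia, however little.
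They are then described by a distribution function $f(t,x,v)\geq0$, and the
model is the Vlasov--Navier--Stokes system
\begin{equation}\label{eq:VNS}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+\e^{-1}\dv_v\bigl((u+g-v)f\bigr)=0,\\[.5ex]
\cN(u)+\nabla\Pi=\displaystyle\int_{\R^3}(v-u)f\,dv,\\[1.5ex]
\dv u=0.
\end{cases}
\end{equation}
Here $\e>0$ is the response time of the particles and the constant vector $g$ is
their terminal velocity. We write $\rho_f=\int f\,dv$ and $j_f=\int vf\,dv$.
If $g=\sigma e_3$ and $\e\to0$, then $f$ concentrates on $v=u+g$, and
$\theta=\sigma\rho_f$ solves \eqref{eq:B} with $u+\sigma e_3$ in place of $u$ in
the transport equation. System \eqref{eq:B} is obtained by neglecting this slip.
The limit $\e\to0$ was justified by H\"ofer \cite{Hof} for a Stokes fluid and by
Ertzbischoff \cite{E} in the half-space; see also Han-Kwan and Michel
\cite{HKM}. The case $g=0$ is the usual model for thin sprays.

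The known theory of \eqref{eq:VNS} is parallel to that of \eqref{eq:B}. For
$g=0$ there are global weak solutions \cite{BDGM}, weak-strong uniqueness
results \cite{HKMMM}, and global strong solutions for small data, due to
Han-Kwan \cite{HK} and Danchin \cite{D}. Non-uniqueness of very weak solutions
is proved in \cite{Li}. Breakdown of classical solutions is known for some
models in which the fluid is compressible \cite{Choi,CJ}.

We call $(u,f)$ a \emph{smooth solution} on a time interval $I$ if
$u\in C^\infty(I;H^k(\R^3))$ for all $k$ and $f\in C^\infty(I;\cS(\R^6))$, where
$\cS$ is the Schwartz class. Our main result reads as follows.

\begin{theo}\label{th:blowup}
Let $\nu,\e,T,\eta$ be positive and $g\in\R^3$. Let $u_0$ be any smooth,
compactly supported, solenoidal vector field, for instance $u_0=0$. There exists
a nonnegative $f_0\in\cS(\R^6)$ such that \eqref{eq:VNS} has a unique smooth
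solution on $[0,T[$ with data $(u_0,f_0)$, and
$$\limsup_{t\to T}\|u(t)\|_{L^\infty}=\infty.$$
Moreover, $f\in C^\infty([0,T];\cS(\R^6))$, the density satisfies
$\rho_f\leq\eta$, and $u$ is smooth up to time $T$ away from the origin.
\end{theo}

Thus no condition on the initial velocity alone can ensure global regularity,
even for arbitrarily dilute sprays. We shall deduce Theorem \ref{th:blowup} from
the fact that particles can reproduce a given force exactly, even along a
singular flow. From now on the singular point is $(t,x)=(0,0)$, and
$d(t,x):=\min(1,|t|+|x|)$.

\begin{defi}\label{def:adm}
An \emph{admissible flow} on $[-T,0]$ is a solenoidal vector field $U$, smooth
on $([-T,0]\times\R^3)\setminus\{(0,0)\}$ and supported in a fixed ball, such
that:
\begin{itemize}
\item[(a)] every space-time derivative of $U$ is bounded by $Cd^{-N}$, where $C$
and $N$ depend on the derivative;
\item[(b)] $\cN(U)+\nabla P=F$ for $t<0$, where $F$ is smooth and compactly
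supported on $[-T,0]\times\R^3$ and vanishes at $(0,0)$ with all its derivatives.
\end{itemize}
\end{defi}

\begin{theo}\label{th:real}
Let $\nu,\e,\eta$ be positive and $g\in\R^3$. Let $U$ be an admissible flow on
$[-T,0]$ and $\mathcal B$ a ball containing its support. Then \eqref{eq:VNS} has
a smooth solution $(u,f)$ on $[-T,0[$, with $f\geq0$, such that
$$u(-T)=U(-T)\ \text{ on }\R^3\qquad\text{and}\qquad
u=U\ \text{ on }[-T,0[\,\times\mathcal B.$$
Moreover, $u-U\in C^\infty([-T,0];H^k)$ for all $k$,
$f\in C^\infty([-T,0];\cS)$, and $|u-U|+\rho_f\leq\eta$.
\end{theo}

The proof of Theorem \ref{th:real} uses only classical tools. To obtain Theorem
\ref{th:blowup} we need one recent result, which we quote without proof.

\begin{theoA}[OpenAI \cite{O}]
For every $\nu>0$ there is an admissible flow $U$ on $[-1,0]$ with
$\limsup_{t\to0}\|U(t)\|_{L^\infty}=\infty$.
\end{theoA}

Let us say where each property is found. The compact supports, the smoothness of
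$F$ and the growth of $U$ are \cite[Theorem 1.1]{O}. The smoothness of $U$ away
from the singular point and the flatness of $F$ are in
\cite[Theorem 3.1 and Lemma 10.2]{O}; see also the account in \cite{CIV} and the
second proof by Lei and Ren \cite{LR}. Property (a) is not displayed in the main
theorem of \cite{O} and is read off from the construction, as follows. In the
concentrating region, each derivative of the velocity is bounded by a negative
power of the concentration scale \cite[Section 9]{O}. Outside that region and
near the origin, the velocity is the explicit swirl \cite[(3.5)]{O}, whose
derivatives are bounded by negative powers of the distance to the axis. In both
regions the relevant scale is bounded below by a power of $d$. We shall not need
the values of the exponents.

\begin{rem}
In Theorem A, as in the forced constructions that began with C\'ordoba and
Mart\'\i nez-Zoroa \cite{CMZ}, the force is a residual that may be chosen freely
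at every time. Constantin, Ignatova and Vicol \cite{CIV} showed that, for the
flow of \cite{O}, it can neither vanish near the singular point nor be analytic
there. In Theorem \ref{th:blowup} only an initial datum is chosen.
\end{rem}

\begin{rem}
An announcement by Alp\"oge and Buckmaster of blow-up for the unforced equations
is reported in \cite{X}. We have not seen that work and do not use it. A
singularity of the unforced Navier--Stokes equations would give one for
\eqref{eq:VNS} with $f=0$ and a particular $u_0\neq0$. It would not contain
either of our theorems.
\end{rem}

\begin{rem}
We do not reach the case $\e=0$. Our data have a rapidly decreasing but unbounded
tail in $v$, which has no counterpart in \eqref{eq:B}. Whether buoyancy can drive
a solution of \eqref{eq:B} from rest to a singularity remains open.
\end{rem}

The idea of the proof is as follows. A beam with speed $V\gg1$ and density $1/V$
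exerts a force of order one. It crosses the support of $U$ almost instantly and
almost without deflection. By Radon inversion, every solenoidal force is
approximately a superposition of such beams. The intensities can be made
nonnegative by adding pairs of opposite beams.

Two difficulties remain. First, the drag $\rho_fU$ must stay smooth, so the beams
have to avoid the singular point. The solenoidal part of a force, however, does
not vanish where the force does. We screen the resulting harmonic pressure by a
second family of beams. Second, we have no stability theory for $U$, so all
errors must be removed exactly. Those near the origin are passed on to faster
beams, which come closer to the singular point. Those far away are absorbed by
the fluid.

Several ingredients have precedents. Fast particles are used in the control
theory of Vlasov equations by Glass \cite{G}, and by Moyano \cite{M} for
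\eqref{eq:VNS} in dimension two; there, particles are injected by a source term.
Superposing beams to obtain a prescribed function is the principle of rotation
therapy \cite{BRL}. Cutting off a vector potential, so that a smooth flow does
not interact with $U$, is also done in \cite{CCN}.

Section \ref{s:tools} collects notation and two lemmas. In Section
\ref{s:kinetic} we prescribe the current of a linear Vlasov equation at a given
distance from the singular point. The theorems are proved in Section
\ref{s:proof}. An estimate for the Navier--Stokes equations is left to the
appendix.

\section{Tools and functional spaces}\label{s:tools}

\subsection{Weighted norms}

Fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$
and supported in $]-1,1[$. For a vector $x$, set $\chi(x)=\chi(|x|)$ and
$\jb x=(1+|x|^2)^{1/2}$. Let
$$H(r,\tau):=\{(t,x):\ |x|\leq r,\ |t|\leq\tau\}.$$
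The sign $\equiv$ denotes equality of vector fields up to a gradient.

We give weight three to time derivatives: if
$\partial^\alpha=\partial_t^{\alpha_0}\partial_x^{\alpha'}$, then
$|\alpha|:=3\alpha_0+|\alpha'|$. For $0<\tau\leq1$ we set
$$\|\phi\|_{m,\tau}:=\max_{|\alpha|\leq m}\ \sup_{t,x}\
\jb x^{7/4}\,\tau^{\alpha_0}|\partial^\alpha\phi(t,x)|,\qquad
\|\phi\|_m:=\|\phi\|_{m,1}.$$
These norms are used for forces. For velocities we use the norms
$\|\cdot\|'_{m,\tau}$ and $\|\cdot\|'_m$, in which $7/4$ is replaced by $5/3$.
For $\tau\leq\tau'$ both families satisfy
\begin{equation}\label{eq:scaled}
\|\phi\|_{m,\tau}\leq\|\phi\|_{m,\tau'}\leq(\tau'/\tau)^m\|\phi\|_{m,\tau}.
\end{equation}
\emph{Continuity} of a map will always refer to locally uniform convergence of
all derivatives, on sets where each of the relevant norms is bounded.

Seeley's operator \cite{S}, applied in the time variable, extends functions
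across an endpoint of a time interval. It is linear, and it is bounded for all
the above norms, uniformly in $\tau$. We shall also use the Poincar\'e operator
$$\cA Z(x):=\int_0^1Z(sx)\times sx\,ds,$$
which satisfies $\curl\cA Z=Z$ if $\dv Z=0$. The values of $\cA Z$ on a ball
centered at the origin depend only on the values of $Z$ on that ball.

\subsection{Line densities}

A \emph{line density} is a smooth function $G(x,\omega)$ on $\R^3\times\Sp$ with
$\omega\cdot\nabla_xG=0$. We write $x^\perp=x-(x\cdot\omega)\omega$ and
$\Omega=x\times\nabla_x+\omega\times\nabla_\omega$. The symbol $\Omega^l$ stands
for any product of $l$ components of $\Omega$. Functions of $|x^\perp|$ are line
densities; they are even in $\omega$ and annihilated by $\Omega$. Spherical
coordinates give, for $L\geq1$,
\begin{equation}\label{eq:sphere}
\int_{|x^\perp|\leq L}d\omega\leq\frac{CL^2}{\jb x^2},\qquad
\int_{\Sp}\frac{d\omega}{\jb{x^\perp}^3}\leq\frac C{\jb x^2},\qquad
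\int_{|x^\perp|\geq L/2}\frac{d\omega}{\jb{x^\perp}^3}\leq\frac C{L\jb x^2}.
\end{equation}
The next lemma represents a function, or a curl, by lines that avoid a ball.

\begin{lem}\label{l:radon}
Let $0\leq r\leq1\leq R$. Let the function $\phi$ and the vector field $A$ be
smooth and supported in $\{r\leq|x|\leq R\}$. There are line densities
$\cT_r\phi$ and $\cT'_rA$, linear in $\phi$ and $A$, which vanish for
$|x^\perp|<r/4$ and satisfy
$$\int_{\Sp}\cT_r\phi\,d\omega=\phi,\qquad
\int_{\Sp}\omega\,\cT'_rA\,d\omega=\curl A.$$
Moreover,
\begin{equation}\label{eq:radon}
|\nabla_x^k\Omega^l\cT_r\phi|\leq
C_{k,l}\,r^{-k-3}R^{4+l}\jb{x^\perp}^{-3}\|\phi\|_{C^{k+l+3}},
\end{equation}
and the same holds for $\cT'_rA$. The factor $r^{-k-3}$ is omitted if $r=0$.
\end{lem}

\begin{proof}
For orthogonal unit vectors $\xi$ and $\omega$, put $\omega'=\xi\times\omega$ and
$$Q_{\xi,\omega}a:=\frac1{4\pi}|D_{\omega'}|\int_\R a(\cdot+s\omega)\,ds,$$
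where $|D_{\omega'}|=(-\partial_{\omega'}^2)^{1/2}$. This operator acts within
each plane orthogonal to $\xi$. Radon's inversion formula in these planes
\cite{Hel} reads
\begin{equation}\label{eq:inv}
a=\int_{\Sp\cap\xi^\perp}Q_{\xi,\omega}a\,d\omega
\qquad\text{for }a\in C_c^\infty(\R^3).
\end{equation}

Let $b(x,\xi)=1-\chi(2\xi\cdot x/r)$, or $b=1$ if $r=0$. For $|x|\geq r$, we have
$b=1$ on a spherical cap of fixed aperture. Hence the number $b_0=\int b\,d\xi$
and the matrix $b_2=\int b\,\xi\otimes\xi\,d\xi$ have bounded inverses there. Put
$\phi_\xi=b\,b_0^{-1}\phi$ and $a_\xi=b\,\xi\cdot b_2^{-1}A$. Then
$\phi=\int\phi_\xi\,d\xi$ and $A=\int a_\xi\,\xi\,d\xi$. We define
$$\cT_r\phi=\int_{\Sp\cap\omega^\perp}Q_{\xi,\omega}\phi_\xi\,d\xi,\qquad
\cT'_rA=\int_{\Sp\cap\omega^\perp}\partial_{\omega'}Q_{\xi,\omega}a_\xi\,d\xi.$$
If $\omega\cdot\nabla k=0$, then $\curl(k\xi)=\omega\,\partial_{\omega'}k$. So
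both identities follow from \eqref{eq:inv} and Fubini's theorem on the set of
orthonormal pairs. The functions $\phi_\xi$ and $a_\xi$ vanish on the planes
where $|\xi\cdot x|<r/4$. As $|\xi\cdot x|\leq|x^\perp|$, this gives the support
property.

Let $a$ be supported in $\{|x|\leq R\}$. We always have
$|Q_{\xi,\omega}a|\leq CR\|a\|_{C^2}$. If $|x^\perp|\geq4R$, then
$Q_{\xi,\omega}a(x)=0$ unless $|\xi\cdot x|\leq R$, which confines $\xi$ to arcs
of length at most $CR/|x^\perp|$. On these arcs
$|\omega'\cdot x|\geq|x^\perp|/2$. The kernel of $|D|$ decays like the inverse
square of the distance, so
$|Q_{\xi,\omega}a(x)|\leq CR^2|x^\perp|^{-2}\|a\|_{L^\infty}$ there. Since
$\nabla_x$ commutes with $Q_{\xi,\omega}$ and
$\|\phi_\xi\|_{C^k}\leq Cr^{-k}\|\phi\|_{C^k}$, we get \eqref{eq:radon} for
$l=0$, and likewise for $A$.

Finally, the construction commutes with rotations. So $\Omega$ may be transferred
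to $\phi$ or $A$ as a Lie derivative, at the cost of one derivative and a factor
$R$.
\end{proof}

\subsection{An estimate for the Navier--Stokes equations}

The following lemma lets the fluid absorb a small force without moving in the
unit ball. It is proved in the appendix.

\begin{lem}\label{l:NS}
There exist $\eta_0>0$ and nondecreasing functions $\Phi_m$ tending to $0$ at
$0$, depending only on $\nu$, with the following property. Let $\cE$ be a vector
field on $[-1,0]\times\R^3$ which vanishes for $|x|\leq1$, has all its norms
$\|\cE\|_m$ finite, and satisfies $\|\cE\|_1\leq\eta_0$. Then there are smooth
vector fields $w$ and $\cC$, depending continuously on $\cE$, such that
$$\cN(w)\equiv\cE+\cC,\qquad\dv w=0,\qquad w(-1)=0.$$
The field $w$ vanishes for $|x|\leq1$, the field $\cC$ is supported in
$\{1\leq|x|\leq2\}$, and
\begin{equation}\label{eq:NS}
\|w\|'_{m+1,\tau}+\|\cC\|_{m-1,\tau}\leq\Phi_m(\|\cE\|_{m,\tau})
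\qquad\text{for }m\geq1\text{ and }0<\tau\leq1.
\end{equation}
\end{lem}

\section{Solutions of the Vlasov equation with prescribed current}\label{s:kinetic}

In this section $I=[-S,0]$ with $S\geq1$, and we study the linear equation
\begin{equation}\label{eq:V}
\partial_th+v\cdot\nabla_xh+E\cdot\nabla_vh=0.
\end{equation}
The field $E(t,x)$ is smooth away from $(0,0)$. For two nondecreasing sequences
of positive numbers $(D_m)$ and $(N_m)$, it satisfies
\begin{equation}\label{eq:E}
|\partial^\alpha E|\leq D_m\,d^{-N_m}\jb x^{-5/3}\qquad\text{for }|\alpha|\leq m.
\end{equation}

\begin{pro}\label{p:main}
There is $c_*\in\,]0,1[$, depending only on $S$, $D_1$ and $N_1$, with the
following property. Let $0<\tau\leq r\leq1$ and $0<\delta\leq c_*\tau^{N_1+1}$.
Let $K$ be a smooth vector field on $I\times\R^3$, supported in $\{|x|\leq3\}$
and vanishing on $H(r,\tau)$. Then \eqref{eq:V} has a nonnegative solution
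$h\in C^\infty(I;\cS)$ with
$$j_h\equiv K+\cR,\qquad\rho_h=\varrho+\cR',$$
such that:
\begin{itemize}
\item[(i)] $h$, $\cR$ and $\cR'$ vanish on $H(2^{-12}r,2^{-12}\tau)$, and
$\varrho$ vanishes for $|x|\leq2^{-6}r$;
\item[(ii)] for all $m\geq3$,
$$\|\varrho\|_{m+2,\tau}\leq C_m\,\tau r^{-n_m}\|K\|_{m,\tau},\qquad
\|(\cR,\cR')\|_{m+2}\leq C'_m\,\delta\tau^{-n_m}\|K\|_{m,\tau},$$
where $n_m$ depends on $m$ and $N_{m+2}$, $C_m$ depends on $m$ and $S$, and
$C'_m$ depends on $m$, $S$, $N_{m+2}$ and $D_{m+2}$;
\item[(iii)] each seminorm of $h$ in $C^\infty(I;\cS)$ is at most
$C\delta^{-n}\|K\|_{n,\tau}$, with $C$ and $n$ independent of $r$, $\tau$,
$\delta$ and $K$;
\item[(iv)] $h$, $\varrho$, $\cR$ and $\cR'$ depend continuously on $(K,E)$.
\end{itemize}
\end{pro}

The errors $\cR$ and $\cR'$ can be made as small as we like through $\delta$. The
density $\varrho$ comes from screening the pressure. It does not depend on
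$\delta$, but it is small when the hole $H(r,\tau)$ is much shorter in time than
it is wide. All three terms gain two derivatives on $K$.

\subsection{Fast beams}

Set $H_k=H(2^{-k}r,2^{-k}\tau)$ and
$\chi_k(t,x)=\chi(2^kt/\tau)\chi(2^kx/r)$. Thus $\chi_k$ is supported in $H_k$
and equals $1$ on $H_{k+1}$.

Fix a frequency $\lambda\geq1$ and put $\Lambda=\lambda/\delta$. For a nonnegative
number or function $B$, we write $\phi=O(B)$ if
$$|\partial^\alpha\phi|\leq C_\alpha\tau^{-n_\alpha}\lambda^{|\alpha|}B
\qquad\text{for all }\alpha.$$
Here $n_\alpha$ depends only on $\alpha$ and $N_{|\alpha|}$, and $C_\alpha$ may
also depend on $S$ and $D_{|\alpha|}$. Since $\tau\leq r$, multiplication by the
cut-off functions $\chi_k$ preserves such bounds.

We extend $E$ to $[-2S,0]$ so that it vanishes near $t=-2S$, and then multiply it
by $1-\chi_{11}$. This does not affect, on $I$, the solutions of \eqref{eq:V}
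that vanish on $H_{11}$. If $c_*$ is small enough, the new field is smooth and
satisfies
\begin{equation}\label{eq:E2}
E=O(\jb x^{-5/3}),\qquad|E|+|\nabla E|\leq\Lambda\jb x^{-5/3}.
\end{equation}
Note also that $\Lambda\geq1/(c_*\tau)$. Fix a nonnegative
$\psi\in C_c^\infty(]1,2[)$ with $\int\psi(s)s^2ds=1$, and let
$c_\psi=\int\psi(s)s^3ds$.

\begin{lem}\label{l:beam}
Let $L\geq\Lambda$ and $V=L^{100}$. Let $G\geq0$ be a line density depending
smoothly on $t\in\R$, with $\Omega^lG=O(B(\lambda L)^l)$ for all $l$ and some
constant $B$. Assume that $G$ vanishes if $|t|\geq4S$, if $|x^\perp|\geq L$, and
if $(t,x^\perp)\in H_{10}$. Set
$$h^0(t,x,v)=V^{-3}\psi\Bigl(\frac{|v|}V\Bigr)\,
G\Bigl(t-\frac{x\cdot v}{|v|^2},\,x,\,\frac v{|v|}\Bigr),$$
and let $h\geq0$ solve \eqref{eq:V} on $[-2S,0]$ with $h(-2S)=h^0(-2S)$. Then
$h^0$ solves the free transport equation, and
\begin{align}
\Bigl(\rho_{h^0}-\int G\,d\omega,\ \
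V^{-1}j_{h^0}-c_\psi\int\omega G\,d\omega\Bigr)
&=O(BL^{-22}\jb x^{-7/4}),\label{eq:beam1}\\
\bigl(\rho_h-\rho_{h^0},\ \ V^{-1}(j_h-j_{h^0})\bigr)
&=O(BV^{-3/2}\jb x^{-2}).\label{eq:beam2}
\end{align}
Moreover, $h$ vanishes on $H_{11}$, is supported in $\{|x|+|v|\leq CV\}$, and
satisfies $|\partial^\alpha\partial_v^\beta h|\leq C\Lambda^nB$, with $C$ and $n$
depending on $\alpha$, $\beta$, $S$ and the constants in \eqref{eq:E}.
\end{lem}

\begin{proof}
The quantities $t-x\cdot v/|v|^2$ and $x^\perp$ are constant along free
trajectories, so $h^0$ is a free solution. In polar coordinates,
$$\rho_{h^0}=\int\psi(s)s^2\int_{\Sp}
G\Bigl(t-\frac{x\cdot\omega}{sV},x,\omega\Bigr)d\omega\,ds,$$
and there is a similar formula for $j_{h^0}$. Removing the time shift changes the
integrand by $O(B\min(1,\lambda^3\jb x/V))$, hence by
$O(B\lambda\jb x^{1/4}V^{-1/4})$. Now \eqref{eq:beam1} follows from
\eqref{eq:sphere}, because $\lambda L^2V^{-1/4}\leq L^{-22}$.

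\emph{Characteristics.} Take a point of the support of $h^0$ with
$t\in[-2S,0]$ and velocity $v$. Let $X^0$ be the free trajectory through it and
$X$ the characteristic of \eqref{eq:V} through it. By \eqref{eq:E2}, we have
$|\dot X-v|\leq2S\Lambda\leq V/2$. So $X\cdot v/|v|$ increases at a rate between
$V/2$ and $3V$, which gives
\begin{equation}\label{eq:along}
\int_{-2S}^0\jb X^{-5/3}dt\leq CV^{-1},\qquad
\int_{-2S}^0\jb X^{-2/3}dt\leq CV^{-2/3}.
\end{equation}
Consequently $|X-X^0|+|\dot X-v|\leq C\Lambda/V$.

Either the line $X^0$ stays at distance at least $2^{-10}r$ from the origin, or
its time of closest approach has modulus at least $2^{-10}\tau$. As $V\tau$ is
large, in both cases $|X^0(t)|\geq2^{-10}r$ for $|t|\leq2^{-11}\tau$. Hence $X$
avoids $H_{11}$. We also have $|X|\leq CV$ and $|X\times\dot X|\leq3LV$.

Both $h$ and $h^0$ are supported in the union of these characteristics. So, for
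fixed $(t,x)$, they are supported in a set of velocities of size at most $3V$ and
of measure at most $CV^3L^2\jb x^{-2}$.

\emph{The difference $k=h-h^0$.} We use
$\omega\times\nabla_\omega=\Omega-x\times\nabla_x$ and $\lambda^2\leq V$. They
show that each $v$-derivative of $h^0$ costs a factor $\lambda(L+|x|)/V$, which
is at most $C\lambda$ on the support. Therefore
\begin{equation}\label{eq:source}
\partial_v^\beta(E\cdot\nabla_vh^0)
=O\bigl(\lambda^{|\beta|}\,BV^{-4}\lambda L\jb x^{-2/3}\bigr).
\end{equation}
The function $k$ vanishes near $t=-2S$ and solves \eqref{eq:V} with right-hand
side $-E\cdot\nabla_vh^0$. Apply $\partial^\alpha\partial_v^\beta$ with
$|\alpha|+|\beta|=m$. The commutators are of two kinds. Some contain derivatives
of $k$ of order $m$, with coefficients bounded by $C(1+|\nabla E|)$. By
\eqref{eq:E2} and \eqref{eq:along}, these coefficients have bounded integrals
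along $X$. The others contain derivatives of lower order, with coefficients
bounded by $CD_m\tau^{-n}$.

By induction on $m$, Gronwall's lemma along $X$, \eqref{eq:source} and
\eqref{eq:along}, we get
$$|\partial^\alpha\partial_v^\beta k|\leq
C\tau^{-n}\lambda^m\,BV^{-3}\,\lambda LV^{-5/3},$$
where $C$ depends on $E$ only through $D_m$ and $N_m$. We integrate in $v$ and
use $\lambda L^3V^{-5/3}\leq V^{-3/2}$ to obtain \eqref{eq:beam2}. The last
assertion follows from $h=h^0+k$.
\end{proof}

\subsection{The case of a single frequency}\label{ss:block}

Let $K_\lambda=O(a)$ be a vector field on $\R\times\R^3$, supported in
$\{|x|\leq6\}$ and vanishing on $H_1$, with $|K_\lambda|\leq a$. We call a
quantity \emph{negligible} if it is $O(a\Lambda^{-10}\jb x^{-7/4})$. We use the
parameters
$$L_1=\Lambda^{100},\quad V_1=L_1^{100},\quad R=V_1^{100},\quad
L_2=R^{100},\quad V_2=L_2^{100}.$$

\medskip\noindent\emph{Step 1: the screening beams.}
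The function $q_0=\Delta^{-1}\dv K_\lambda$ is harmonic in $x$ on $H_1$, and
$|q_0|\leq Ca$. Set
\begin{equation}\label{eq:rho}
\varrho_\lambda(t)=-\int_{-\infty}^t\Delta(\chi_2q_0)\,dt'.
\end{equation}
This function is supported in $\{r/8\leq|x|\leq r/4\}$. Interior estimates for
harmonic functions give $\varrho_\lambda=O(a)$ and
$|\nabla^k\varrho_\lambda|\leq C\tau r^{-k-2}a$. By Lemma \ref{l:radon},
\begin{equation}\label{eq:gamma}
\gamma_\lambda:=\sup\,\jb{x^\perp}^3|\cT_{r/8}\varrho_\lambda|\leq C\tau r^{-8}a.
\end{equation}
Let $G_*=(1-\chi(2^5x^\perp/r))\jb{x^\perp}^{-3}$ and $\Gamma=\int G_*\,d\omega$.
The function $\Gamma$ is independent of time, vanishes for $|x|\leq2^{-6}r$, and
satisfies $|\nabla^k\Gamma|\leq Cr^{-k}\jb x^{-2}$.

On the support of $\cT_{r/8}\varrho_\lambda$ we have $G_*=\jb{x^\perp}^{-3}$.
Hence the line density
$$G_1=\chi\Bigl(\frac t{4S}\Bigr)\chi\Bigl(\frac{x^\perp}{L_1}\Bigr)
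\bigl(\cT_{r/8}\varrho_\lambda+\gamma_\lambda G_*\bigr)$$
is nonnegative. It vanishes for $|x^\perp|\leq2^{-6}r$. Lemma \ref{l:beam}
applies with $L=L_1$ and $B=a\lambda^3$, and yields $h_1^0$ and $h_1$. By
\eqref{eq:beam1} and the last inequality of \eqref{eq:sphere},
\begin{equation}\label{eq:rho1}
\rho_{h_1^0}=\varrho_\lambda+\gamma_\lambda\Gamma+O(a\Lambda^{-20}\jb x^{-7/4})
\qquad\text{for }|t|\leq2S.
\end{equation}
By \eqref{eq:beam2}, both $\rho_{h_1}-\rho_{h_1^0}$ and $j_{h_1}-j_{h_1^0}$ are
negligible.

\medskip\noindent\emph{Step 2: the remaining current.}
For $|t|\leq2S$, put
$$W=K_\lambda-j_{h_1^0},\qquad q=\Delta^{-1}\dv W,\qquad Z=W-\nabla q.$$
The field $W$ vanishes on $H_6$, is supported in $\{|x|\leq CV_1\}$, and is
$O(aV_1^2)$. Hence $Z=O(aV_1^6\jb x^{-2})$ and $\cA Z=O(aV_1^6\jb x^{-7/8})$.

Conservation of mass gives $\dv j_{h_1^0}=-\partial_t\rho_{h_1^0}$. Together with
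\eqref{eq:rho} and $\partial_t\Gamma=0$, this yields
$$q=(1-\chi_2)q_0+\Delta^{-1}\partial_t
\bigl(\rho_{h_1^0}-\varrho_\lambda-\gamma_\lambda\Gamma\bigr).$$
The convolution of $|x|^{-2}$ with $\jb x^{-7/4}$ is bounded. So
\eqref{eq:rho1} implies
\begin{equation}\label{eq:screen}
\nabla q=O(a\Lambda^{-17})\qquad\text{on }H_3.
\end{equation}
This is the purpose of Step 1. It follows that $Z$ and $\cA Z$ are negligible on
$H_6$. Define
$$A=\chi\Bigl(\frac t{2S}\Bigr)\chi\Bigl(\frac xR\Bigr)(1-\chi_6)\,\cA Z.$$
Then $A=O(aV_1^6)$, and $A$ vanishes on $H_7$. The truncation at radius $R$
changes the curl by $O(aV_1^6R^{-1/8}\jb x^{-7/4})$. Hence $\curl A-Z$ is
negligible on $I\times\R^3$.

\medskip\noindent\emph{Step 3: the driving beams.}
Set
$$G'=\chi(2^7t/\tau)\,\cT'_{2^{-7}r}A+\bigl(1-\chi(2^7t/\tau)\bigr)\cT'_0A.$$
The first term makes sense because $A$ vanishes on $H_7$. By Lemma
\ref{l:radon}, $G'$ vanishes for $(t,x^\perp)\in H_9$, and
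$$\int\omega G'\,d\omega=\curl A,\qquad
\Omega^lG'=O\bigl(aR^5(\lambda R)^l\jb{x^\perp}^{-3}\bigr).$$
With $\gamma'=\sup\jb{x^\perp}^3|G'|$, the line density
$$G_2=\frac1{c_\psi V_2}\,\chi\Bigl(\frac t{4S}\Bigr)
\chi\Bigl(\frac{x^\perp}{L_2}\Bigr)
\Bigl(G'+\gamma'\bigl(1-\chi_9(t,x^\perp)\bigr)\jb{x^\perp}^{-3}\Bigr)$$
is nonnegative. Lemma \ref{l:beam} applies with $L=L_2$ and $B=aR^5/V_2$, and
yields a solution $h_2$.

The term containing $\gamma'$ is even in $\omega$, so it does not contribute to
$\int\omega G_2\,d\omega$. By \eqref{eq:sphere}, \eqref{eq:beam1} and
\eqref{eq:beam2}, we have on $I\times\R^3$
$$j_{h_2}-\curl A=O(aR^5L_2^{-1}\jb x^{-7/4}),\qquad
\rho_{h_2}=O(aR^5V_2^{-1}\jb x^{-7/4}).$$
Both quantities are negligible.

\medskip\noindent\emph{Step 4: conclusion.}
Let $h_\lambda=h_1+h_2$ and $q_\lambda=q-\chi_{11}\,(q-q(t,0))$. Then
$\nabla q_\lambda$ vanishes on $H_{12}$, and $\nabla q_\lambda-\nabla q$ is
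negligible by \eqref{eq:screen}. Since $j_{h_1^0}+Z=K_\lambda-\nabla q$, the two
remainders
\begin{equation}\label{eq:block}
\cR_\lambda:=j_{h_\lambda}-K_\lambda+\nabla q_\lambda,\qquad
\cR'_\lambda:=\rho_{h_\lambda}-\varrho_\lambda-\gamma_\lambda\Gamma
\end{equation}
are negligible on $I\times\R^3$. They vanish on $H_{12}$. By the last assertion
of Lemma \ref{l:beam}, each seminorm of $h_\lambda$ is at most $C\Lambda^na$ for
some $C$ and $n$.

\subsection{Proof of Proposition \ref{p:main}}

Extend $K$ to all times by Seeley's operator. Let $(\Delta_\lambda)$, with
$\lambda=1,2,4,\dots$, be a nonhomogeneous Littlewood--Paley decomposition
adapted to the dilations $(t,x)\mapsto(\lambda^3t/\tau,\lambda x)$. Put
$a_\lambda=\|\Delta_\lambda K\|_{L^\infty}$.

For $\lambda>1$, at each point of the spectrum of $\Delta_\lambda$, either the
time frequency is at least $c\lambda^3/\tau$ or the space frequency is at least
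$c\lambda$. Therefore $a_\lambda\leq C\lambda^{-3k}\|K\|_{3k,\tau}$ for all
integers $k\geq0$. In particular,
\begin{equation}\label{eq:LP}
a_\lambda\leq C_m\lambda^{2-m}\|K\|_{m,\tau},\qquad
\sum_\lambda a_\lambda\leq C\|K\|_{3,\tau}.
\end{equation}
The fields $K_\lambda=\chi(x/6)(1-\chi_0)\Delta_\lambda K$ add up to $K$ on
$I\times\R^3$. By Bernstein's inequality, they satisfy the assumptions of Section
\ref{ss:block} with $a=a_\lambda$.

We define $h$, $\cR$, $\cR'$ and $\varrho$ as the sums over $\lambda$ of
$h_\lambda$, $\cR_\lambda$, $\cR'_\lambda$ and
$\varrho_\lambda+\gamma_\lambda\Gamma$. Convergence and property (iii) follow
from \eqref{eq:LP}, and (i) holds term by term. By \eqref{eq:block}, the field
$j_h-K-\cR$ is curl free, hence a gradient. Since the remainders are negligible,
$$\|(\cR,\cR')\|_{m+2}\leq C\tau^{-n}\sum_\lambda
\lambda^{m+2}\Bigl(\frac\delta\lambda\Bigr)^{10}a_\lambda
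\leq C'_m\,\delta\tau^{-n}\|K\|_{m,\tau}.$$

By linearity, $\sum\varrho_\lambda$ is given on $I$ by \eqref{eq:rho} with
$q_0=\Delta^{-1}\dv K$. Interior estimates for harmonic functions thus give
$$\Bigl|(\tau\partial_t)^l\nabla^k\sum_\lambda\varrho_\lambda\Bigr|
\leq C\tau r^{-k-2}\max_{l'\leq\max(l-1,0)}
\|(\tau\partial_t)^{l'}K\|_{L^\infty}.$$
If $3l+k\leq m+2$, the right-hand side is at most
$C\tau r^{-m-4}\|K\|_{m,\tau}$. Also,
$\sum\gamma_\lambda\leq C\tau r^{-8}\|K\|_{3,\tau}$ by \eqref{eq:gamma} and
\eqref{eq:LP}. This proves (ii).

For each $\lambda$, the line densities, the free solutions and $q_\lambda$ depend
only on $K$, and do so continuously. The solutions $h_1$ and $h_2$ have supports
in a fixed compact set and depend continuously on $E$ through the
characteristics. The series converge uniformly on bounded sets, so (iv)
follows.\qed

\section{Existence of singular solutions}\label{s:proof}

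We prove Theorem \ref{th:real} in three stages:
\begin{enumerate}
\item transfer Proposition \ref{p:main} to the first equation of \eqref{eq:VNS};
\item for a given force acting outside the unit ball, remove all inner errors by
a recursion on the distance to the singular point;
\item determine that force by a fixed point argument.
\end{enumerate}
Changing the units of length and time, and multiplying $f$ by a constant, only
changes $\nu$, $\e$ and $g$. So we may assume that $T=1$, that $|g|\leq1$, and
that $\mathcal B$ and the support of $F$ lie in $\{|x|\leq1\}$. Constants may now
depend on $U$, $F$, $\nu$ and $\e$.

\subsection{The drag force at one scale}

Let $u=U+w$, where all the norms $\|w\|'_m$ are finite and $\|w\|'_1\leq1$.
Consider the change of variables
$$s=\e(1-e^{-t/\e}),\qquad y=x-gt,\qquad p=e^{t/\e}(v-g),\qquad
f=e^{3t/\e}h(s,y,p).$$
It turns the first equation of \eqref{eq:VNS} into \eqref{eq:V}, with
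$S=\e(e^{1/\e}-1)$ and $E=\e^{-1}e^{2t/\e}u$. Moreover,
$$\rho_f=\rho_h,\qquad\int(v-u)f\,dv=e^{-t/\e}j_h+(g-u)\rho_h.$$
Condition \eqref{eq:E} holds with exponents $N_m$ that depend only on $U$, and
with $D_m=C(1+\|w\|'_m)$.

The change of variables preserves gradients. It preserves the norms
$\|\cdot\|_{m,\tau}$ up to constants independent of $\tau$. If
$\tau\leq\min(r,\e)$, a function that vanishes on $H(r,\tau)$ in one system of
variables vanishes on $H(r/2,\tau/2)$ in the other.

\begin{lem}\label{l:drag}
There is $c_*>0$ with the following property. Let $0<r\leq1$,
$0<\tau\leq\min(r,\e)$ and $0<\delta\leq c_*\tau^{N_1+1}$. Let $K$ be smooth on
$[-1,0]\times\R^3$, supported in $\{|x|\leq2\}$ and zero on $H(r,\tau)$. Then the
first equation of \eqref{eq:VNS} has a nonnegative solution $f$ such that
$$\int(v-u)f\,dv\equiv K+\cD,$$
where $\cD$ vanishes on $H(2^{-14}r,2^{-14}\tau)$ and depends continuously on
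$(K,w)$. For $m\geq3$,
\begin{equation}\label{eq:drag}
\|(\cD,\rho_f)\|_{m+2,\tau}\leq
\bigl(C_m\tau r^{-n_m}+C'_m\delta\tau^{-n_m}\bigr)\|K\|_{m,\tau}.
\end{equation}
The exponent $n_m$ does not depend on $w$. The constant $C_m$ depends on $w$ only
through a bound for $\|w\|'_{m+2,\tau}$, and $C'_m$ only through a bound for
$\|w\|'_{m+2}$. Finally, $f$ satisfies (iii) of Proposition \ref{p:main}.
\end{lem}

\begin{proof}
Apply Proposition \ref{p:main} to $e^{t/\e}K$ in the variables $(s,y)$, with
$r/2$ and $\tau/2$. Set
$$\cD=e^{-t/\e}\cR+(g-U-w)(\varrho+\cR').$$
We have $d\geq cr$ on the support of $\varrho$, and $d\geq c\tau$ on that of
$\cR'$. By Definition \ref{def:adm}(a), the derivatives of $U$ are bounded there
by powers of $1/r$ and of $1/\tau$, respectively. So \eqref{eq:drag} follows from
(ii) and Leibniz's formula, after increasing $n_m$.
\end{proof}

\subsection{The recursion over scales}

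Let $\kappa=n_3+1$ and $\kappa'=\kappa(n_3+N_1+2)$. For $i\geq0$, set
$$r_i=2^{-14i},\qquad\tau_i=\tau_0r_i^\kappa,\qquad\delta_i=\delta_0r_i^{\kappa'}.$$
The numbers $\tau_0\leq\min(1,\e)$ and $\delta_0\leq c_*\tau_0^{N_1+1}$ will be
fixed below. Each triple $(r_i,\tau_i,\delta_i)$ then meets the conditions of
Lemma \ref{l:drag}. We say that a sequence \emph{decays rapidly} if it is bounded
by $C_lr_i^l$ for every $l$.

Let $\varphi_i=\chi(t/2\tau_i)\chi(x/2r_i)$. We split the force as $F=\sum F_i$,
with
$$F_0=(1-\varphi_0)F,\qquad F_i=(\varphi_{i-1}-\varphi_i)F\quad\text{for }i\geq1.$$
The field $F_i$ vanishes on $H(r_i,\tau_i)$. For $i\geq1$ it is supported in
$\{d\leq4r_{i-1}\}$. As $F$ is flat at $(0,0)$, the norms $\|F_i\|_{m,\tau_i}$
decay rapidly for each $m$, with constants independent of $\tau_0$.

Fix $M_4\in\,]0,\eta_0]$ so that $\Phi_4(M_4)\leq\min(1,\eta/2)$. Let $\cE$ be as
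in Lemma \ref{l:NS}, with $\|\cE\|_{4,\tau_0}\leq M_4$. Let $w$ and $\cC$ be
given by that lemma, and put $u=U+w$. Since $w$ vanishes on the unit ball,
\begin{equation}\label{eq:fluid}
\cN(u)\equiv F+\cE+\cC.
\end{equation}

Start from $K_0=F_0+\cC$. Given $K_i$, let $f_i$ and $\cD_i$ be provided by Lemma
\ref{l:drag} with parameters $(r_i,\tau_i,\delta_i)$, and set
\begin{equation}\label{eq:rec}
K_{i+1}=F_{i+1}-\chi(x/2)\,\cD_i.
\end{equation}
This field is smooth, is supported in $\{|x|\leq2\}$, and vanishes on
$H(r_{i+1},\tau_{i+1})$. So the recursion goes on indefinitely. The errors which
it does not remove add up to
$$\Psi(\cE):=\bigl(1-\chi(x/2)\bigr)\sum_{i\geq0}\cD_i.$$

\medskip\noindent\emph{Low norms.}
By \eqref{eq:NS}, we have $\|w\|'_{5,\tau_0}+\|\cC\|_{3,\tau_0}\leq1$. In view of
\eqref{eq:scaled}, the constant $C_3$ in \eqref{eq:drag} is independent of $i$,
$\tau_0$ and $\delta_0$, while $C'_3$ is independent of $i$ and $\delta_0$.
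Writing $k_i=\|K_i\|_{3,\tau_i}$, we get from the choice of $\kappa$ and
$\kappa'$
\begin{equation}\label{eq:low}
\|(\cD_i,\rho_{f_i})\|_{5,\tau_i}\leq\mu\,r_ik_i,\qquad
\mu:=C_3\tau_0+C'_3\delta_0\tau_0^{-n_3}.
\end{equation}
We can make $\mu$ arbitrarily small by choosing first $\tau_0$ and then
$\delta_0$. If $\mu\leq1$, then
$$k_0\leq C,\qquad k_{i+1}\leq\|F_{i+1}\|_{3,\tau_{i+1}}+Cr_ik_i.$$
Hence $y_i=k_i/r_i^l$ satisfies $y_{i+1}\leq C_l(1+r_iy_i)$, and is therefore
bounded. So $(k_i)$ decays rapidly, with constants independent of $\tau_0$ and
$\delta_0$. By \eqref{eq:scaled} and \eqref{eq:low},
\begin{equation}\label{eq:small}
\|\Psi(\cE)\|_{4,\tau_0}+\sum_i\|\rho_{f_i}\|_{L^\infty}
\leq C\mu\sum_ir_i^{1-4\kappa}k_i\leq C\mu.
\end{equation}
We now fix $\tau_0$ and $\delta_0$ so that $\mu\leq1$ and the right-hand side is
at most $\min(M_4,\eta/2)$.

\medskip\noindent\emph{High norms.}
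We claim that there are constants $M_5,M_6,\dots$ such that the following holds
for every $m\geq4$. If $\|\cE\|_{l,\tau_0}\leq M_l$ for $4\leq l\leq m$, then
$\|K_i\|_{m-1,\tau_i}$ decays rapidly, uniformly in $\cE$, and
\begin{equation}\label{eq:high}
\|\Psi(\cE)\|_{m+1,\tau_0}\leq M_{m+1}.
\end{equation}
We argue by induction on $m$. By \eqref{eq:NS}, the norms $\|w\|'_{m+1}$ and
$\|\cC\|_{m-1}$ are bounded in terms of $M_m$. So, at all orders up to $m-1$, the
factor in \eqref{eq:drag} is at most a fixed power of $1/r_i$, times a constant.

For $m=4$, the rapid decay of $\|K_i\|_{m-1,\tau_i}$ was proved above. For
$m\geq5$, the norms $\|K_i\|_{m-2,\tau_i}$ decay rapidly by the induction
hypothesis. Then so do the norms $\|\cD_i\|_{m,\tau_i}$, by \eqref{eq:drag}, and
the norms $\|K_i\|_{m-1,\tau_i}$, by \eqref{eq:rec}.

In both cases, \eqref{eq:drag} now shows that $\|\cD_i\|_{m+1,\tau_i}$ decays
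rapidly. By \eqref{eq:scaled}, this bounds $\|\Psi(\cE)\|_{m+1,\tau_0}$ in terms
of $M_4,\dots,M_m$. We take that bound as $M_{m+1}$.

\subsection{Proof of Theorem \ref{th:real}}

Let $\mathcal X$ be the set of smooth vector fields $\cE$ on $[-1,0]\times\R^3$
which vanish for $|x|\leq1$ and satisfy $\|\cE\|_{m,\tau_0}\leq M_m$ for all
$m\geq4$. It is convex, and it is compact in $C^\infty([-1,0]\times\R^3)$ by
Ascoli's theorem. By \eqref{eq:small} and \eqref{eq:high}, $\Psi$ maps
$\mathcal X$ into itself. Each $\cD_i$ depends continuously on $\cE$, and the
series defining $\Psi$ converges uniformly on $\mathcal X$. So $\Psi$ is
continuous, and the Schauder--Tychonoff theorem gives a fixed point $\cE$.

For this $\cE$, let $f=\sum f_i$. Each seminorm of $f_i$ is at most
$C\delta_i^{-n}\|K_i\|_{n,\tau_i}$, and therefore decays rapidly. Hence
$f\in C^\infty([-1,0];\cS)$. It is nonnegative and, by linearity, it solves the
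first equation of \eqref{eq:VNS} for $t<0$. Summing over $i$ and using
\eqref{eq:rec} and \eqref{eq:fluid}, we find that for $t<0$
$$\int(v-u)f\,dv\equiv\sum_i(K_i+\cD_i)=F+\cC+\Psi(\cE)=F+\cC+\cE\equiv\cN(u).$$
This is the second equation of \eqref{eq:VNS}.

All the derivatives of $w=u-U$ are bounded by $C\jb x^{-5/3}$, which is square
integrable. So $w\in C^\infty([-1,0];H^k)$ for all $k$, and the equation shows
that $\nabla\Pi(t)\in H^k$ for $t<0$. Finally, $w$ vanishes for $t=-1$ and for
$|x|\leq1$. We have $|w|\leq\eta/2$ by the choice of $M_4$, and
$\rho_f\leq\eta/2$ by \eqref{eq:small}.\qed

\subsection{Proof of Theorem \ref{th:blowup}}

We work on $[-T,0]$. Let $U$ be the flow of Theorem A, with pressure $P$ and
force $F$. Let $\zeta(t)$ be smooth, equal to $0$ for $t\leq-\frac12\min(T,1)$
and to $1$ near $t=0$. Put $\widetilde U=(1-\zeta)u_0+\zeta U$. The field
$\cN(\widetilde U)+\nabla(\zeta P)$ is smooth for $t<0$, is supported in a fixed
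ball, and equals $F$ near $t=0$. So $\widetilde U$ is admissible, and
$\widetilde U(-T)=u_0$. Theorem \ref{th:real} then gives a solution with all the
stated properties.

It remains to check uniqueness. Let $(u_1,f_1)$ and $(u_2,f_2)$ be smooth
solutions with the same data, and let $(\bar u,\bar f)$ be their difference. The
source term in the equation for $\bar f$ is $-\e^{-1}\bar u\cdot\nabla_vf_2$. On
any compact time interval,
$$\|\jb v^3\,\bar u\cdot\nabla_vf_2\|_{L^2}\leq C\|\bar u\|_{L^2},\qquad
\Bigl\|\int\jb v|\bar f|\,dv\Bigr\|_{L^2}\leq C\|\jb v^3\bar f\|_{L^2},$$
and the functions $u_i$, $\nabla u_i$ and $\rho_{f_i}$ are bounded. Energy
estimates for the two equations thus give $Y'\leq CY$ for
$Y=\|\bar u\|_{L^2}^2+\|\jb v^3\bar f\|_{L^2}^2$. Hence $Y=0$.\qed

\section{Appendix}

We prove Lemma \ref{l:NS}. Let $\cP$ be the Leray projector, and write
$[\phi]_\beta=\sup_x\jb x^\beta|\phi(x)|$. The kernel of $\cP$ is a singular
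integral kernel of size $|x|^{-3}$, and that of $\nabla e^{\nu t\Delta}\cP$ is
bounded by $C(|x|+\sqrt t)^{-4}$. So, for $0<t\leq1$,
\begin{equation}\label{eq:kernels}
[\cP\phi]_{5/3}\leq C\bigl([\phi]_{7/4}+[\nabla\phi]_{7/4}\bigr),\qquad
[e^{\nu t\Delta}\phi]_{5/3}+\sqrt t\,[\nabla e^{\nu t\Delta}\cP\phi]_{5/3}
\leq C[\phi]_{5/3}.
\end{equation}
The gap between the two exponents absorbs a logarithm in the first inequality.

If $\eta_0$ is small, the contraction principle gives a unique small solution of
$$z(t)=\int_{-1}^te^{\nu(t-t')\Delta}\cP\bigl(\cE-\dv(z\otimes z)\bigr)dt',$$
and $\|z\|'_0\leq C\|\cE\|_1$. For $k\geq0$, we write
$$\nabla^{k+1}z(t)=\int_{-1}^t\nabla e^{\nu(t-t')\Delta}\cP\,
\nabla^k(\cE-z\cdot\nabla z)\,dt'.$$
The term $z\cdot\nabla\nabla^kz$ is absorbed by the left-hand side, because $z$
is small. The other terms contain at most $k$ derivatives of $z$. By induction,
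the space derivatives of $z$ up to order $m+1$ are bounded in terms of
$\|\cE\|_{m,\tau}$. These bounds hold for the Picard iterates as well, which
justifies the computation.

For time derivatives we use the equation
$\partial_tz=\nu\Delta z+\cP(\cE-z\cdot\nabla z)$. By \eqref{eq:kernels}, the
quantity $[\tau^{\alpha_0}\partial^\alpha\partial_tz]_{5/3}$ is controlled by
$\|\cE\|_{|\alpha|+1,\tau}$ and by the scaled derivatives of $z$ of order at most
$|\alpha|+2$ that contain at most $\alpha_0$ time derivatives. Recall that a time
derivative has weight three. Induction on $\alpha_0$ therefore gives
$$\|z\|'_{m+1,\tau}+\|\partial_tz\|'_{m-1,\tau}+\|\nabla\pi\|'_{m-1,\tau}
\leq\Phi_m(\|\cE\|_{m,\tau}).$$
Here $\pi$ is defined by $\cN(z)+\nabla\pi=\cE$ and $\pi(t,0)=0$, and $\Phi_m$ is
a polynomial with nonnegative coefficients and no constant term, independent of
$\tau$.

Finally, with $\widetilde\chi=\chi(x/2)$, set
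$$w=z-\curl(\widetilde\chi\,\cA z)
=(1-\widetilde\chi)z-\nabla\widetilde\chi\times\cA z,\qquad
\cC=\cN(w)+\nabla\bigl((1-\widetilde\chi)\pi\bigr)-\cE.$$
Both fields vanish for $|x|\leq1$. For $|x|\geq2$ we have $w=z$ and $\cC=0$. The
operator $\cA$ loses no derivative on $\{|x|\leq2\}$, so \eqref{eq:NS} follows
after increasing $\Phi_m$. Continuity in $\cE$ follows from these bounds,
Ascoli's theorem, dominated convergence in the integral equation, and the
uniqueness of its small solution.\qed

\end{document}
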